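\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\title{Duality for nefness in higher codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{mythm}{Theorem}
\newtheorem{mylem}{Lemma}
\newtheorem{myprop}{Proposition}
\newtheorem{mycor}{Corollary}
\theoremstyle{remark}
\newtheorem{myrem}{Remark}
\begin{document}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\P{\mathbb{P}}
\def\cO{\mathcal{O}}
\def\cN{\mathcal{N}}
\def\cM{\mathcal{M}}
\def\cE{\mathcal{E}}
\def\cD{\mathcal{D}}
\def\vol{\operatorname{vol}}
\def\ord{\operatorname{ord}}
\def\codim{\operatorname{codim}}
\def\Pic{\operatorname{Pic}}
\def\NS{\mathrm{NS}}
\maketitle

\begin{abstract}
We determine, for every $k$, the dual of the cone of classes that are nef in codimension $k$ on a compact K\"ahler manifold, and more generally on a manifold in Fujiki's class $\mathcal C$. For projective manifolds this solves the duality problem of Debarre and Lazarsfeld. The proof shows that all minimal multiplicities, and in particular the divisorial Zariski decomposition, are suprema of classical Zariski decompositions on moving surfaces, or of their numerical analogues in the K\"ahler case. In the last section, we show that curves on small modifications do not generate the dual cone in general. This gives a negative answer to a question of Payne.
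\end{abstract}

\section{Introduction}
\paragraph{}
The two classical positive cones of a projective manifold are described by curves. A divisor is nef when it is non-negative on all curves, and by \cite{BDPP} it is pseudo-effective (psef) exactly when it is non-negative on all movable curves. The K\"ahler versions of these dualities are due to Demailly and P\u{a}un \cite{DP04} and to Tosatti \cite{Tos26}.

Between the two cones there is a chain
$$\cN=\cN_n\subset\cdots\subset\cN_1\subset\cN_0=\cE .$$
Following Wu \cite{Wu}, a psef class $\alpha$ lies in $\cN_k$, and is called nef in codimension $k$, if Boucksom's minimal multiplicity $\nu(\alpha,V)$ vanishes for all irreducible analytic subsets $V$ of codimension at most $k$. Thus $\cN_1$ is the modified nef cone of \cite{Bou04}, whose algebraic part is the closed cone of movable divisors.

Debarre and Lazarsfeld asked for a description of the duals of the intermediate cones in terms of moving curves (see \cite{Pay06}, \cite{Leh11}). The first guess, stated as a conjecture in \cite[Remark 5]{Wu}, is to take the curves whose deformations sweep out a subvariety of codimension at most $k$. Payne \cite{Pay06} showed that this fails on a toric threefold. He also proved that it becomes true for toric varieties if one adds the corresponding curves on small $\Q$-factorial modifications, and asked about the general case. Duality in Payne's form is known in situations where flips are available, notably for Mori dream spaces; see Choi \cite{Cho12a}, \cite{Cho12b} and \cite{BDPS}.

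In this paper we obtain a duality theorem with no hypothesis on the existence of flips. The point is that contractions which do not exist on $X$ still exist on the surfaces moving in $X$, and that these surfaces detect all minimal multiplicities.

Let $X$ be a connected compact complex manifold of dimension $n\ge2$. A \emph{model} of $X$ is a modification $\pi:Y\to X$ with $Y$ a compact K\"ahler manifold. We always assume that $X$ has a model, i.e.\ that $X$ is in Fujiki's class $\mathcal C$. A \emph{polarised model} is a model together with a K\"ahler class $\omega$ on $Y$. It carries the bilinear form
$$q_\omega(\beta,\beta')=(\beta\cdot\beta'\cdot\omega^{n-2}),\qquad \beta,\beta'\in H^{1,1}(Y,\R).$$
We use the same symbol for a divisor and for its class.

\paragraph{}
\textbf{Definition A.}
On a polarised model, let $E,F_1,\dots,F_r$ ($r\ge0$) be distinct prime divisors such that the matrix $(q_\omega(F_i,F_j))$ is negative definite. Let
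$$R=R(E;F_1,\dots,F_r)=E+\sum m_iF_i$$
be the $\R$-divisor determined by $q_\omega(R,F_i)=0$ for all $i$. It is effective. We denote by $\cM_k\subset H^{n-1,n-1}(X,\R)$ the closed convex cone generated, over all polarised models, by the classes
$$\pi_*(\omega^{n-1})\qquad\text{and}\qquad \pi_*(\omega^{n-2}\cdot R),$$
where $\codim\pi(E)\le k$ and $\codim\pi(F_i)>k$ for all $i$.

\paragraph{}
\textbf{Theorem A.}
Let $0\le k\le n$. A class $\alpha\in H^{1,1}_{BC}(X,\R)$ is nef in codimension $k$ if and only if $(\alpha\cdot\gamma)\ge0$ for all $\gamma\in\cM_k$. If $X$ is projective and $\alpha\in\NS_\R(X)$, it is enough to test the generators with $\omega$ very ample. These are classes of effective $1$-cycles with rational coefficients.

\paragraph{}
For $k=0$ only the movable classes occur, and for $k=n$ there are no divisors $F_i$. These are the two known cases. In general, take $\omega$ very ample and let $S\subset Y$ be a general complete intersection surface. By Grauert's criterion, the curves $F_i\cap S$ can be contracted, which gives a normal analytic surface $S'$. Then $R|_S$ is Mumford's pull-back of the image of the irreducible curve $E\cap S$. So $S'$ plays the role of the small modification in Payne's statement.

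The form $q_\omega$ has the formal properties of the intersection form of a surface. In Section 3 we use it to attach to each psef class $\beta$ on $Y$ a negative part $N_\omega(\beta)$. In the algebraic case, $N_\omega(\beta)|_S$ is the negative part of the classical Zariski decomposition of $\beta|_S$, for $S$ very general. Theorem A is deduced in Section 5 from the following exact formula, which is proved in Section 4.

\paragraph{}
\textbf{Theorem B.}
Let $\alpha$ be a psef class on $X$, and let $E$ be a prime divisor on a model $\pi_0:Y_0\to X$. Then
$$\nu(\pi_0^*\alpha,E)=\sup_{(Y,\omega)}\ \ord_E N_\omega(\pi^*\alpha).$$
Here $(Y,\omega)$ runs over the polarised models dominating $Y_0$, and $\ord_E$ is the coefficient of the strict transform of $E$. If $X$ is projective and $\alpha\in\NS_\R(X)$, one may take $\omega$ very ample.

\paragraph{}
For a big class, the left-hand side is an infimum over positive currents. The right-hand side involves only intersection numbers. The proof is a numerical version of the domination principle of pluripotential theory. Its main input is the orthogonality of approximate Zariski decompositions \cite{BDPP}, which in the non-projective case rests on the recent preprint \cite{Tos26}.

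The closest earlier results for arbitrary projective manifolds concern $k=1$. Nakayama \cite[Chapter III]{Nak} introduced the $\nu$-decomposition, defined by restriction to prime divisors, whose negative part is a lower bound for that of the divisorial Zariski decomposition. Lehmann \cite{Leh11} characterised movable divisors by intersections with curves on birational models. His test is not linear in the divisor, since it uses a transform that involves the divisorial Zariski decomposition. A related criterion for nef $b$-divisor classes appears in the work of Dang and Favre \cite{DF21}. For $k=1$ and algebraic classes, Corollary 2 below is close to these criteria.

Finally, we show in Section 6 that the reducible cycles of Definition A cannot be replaced by curves on small modifications.

\paragraph{}
\textbf{Theorem C.}
For every $n\ge3$, there are a projective manifold $X$ of dimension $n$ and a big line bundle $L$ on $X$ with the following properties.

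(1) $L$ is not nef in codimension $1$.

(2) $L$ has negative degree on only finitely many irreducible curves, and its restriction to every subvariety of dimension at least $2$ is psef.

(3) Every small modification $X\dashrightarrow X'$, with $X'$ normal, projective and $\Q$-factorial, is an isomorphism.

\paragraph{}
Hence Payne's question has a negative answer for all $1\le k\le n-2$. The same example disproves the P\u{a}un-type criterion conjectured in \cite[Remark 6]{Wu}. Corollary 2 is a corrected form of that criterion.

\section{Minimal multiplicities on models}
We begin with the facts from \cite[Sections 2 and 3]{Bou04} that we need; see also \cite[Section 2]{Wu}. Let $V$ be an irreducible analytic subset of a compact complex manifold.

\medskip
(a) The function $\alpha\mapsto\nu(\alpha,V)$ is convex, homogeneous and lower semi-continuous on the psef cone. In particular,
$$\nu(\alpha,V)=\lim_{\varepsilon\to0^+}\nu(\alpha+\varepsilon\beta,V)\qquad\text{for all psef }\alpha,\beta .$$

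(b) For every positive current $T\in\alpha$, we have $\nu(\alpha,V)\le\nu(T,V)$. Equality holds if $\alpha$ is big and $T$ has minimal singularities.

\medskip
(c) For $\beta$ psef, the sum $N(\beta)=\sum_D\nu(\beta,D)D$ over prime divisors is finite. The class $Z(\beta)=\beta-N(\beta)$ is nef in codimension $1$, and its restriction to every prime divisor is psef. On a polarised model, this gives
\begin{equation}\label{Z}
q_\omega(Z(\beta),D)\ge0\qquad\text{for every prime divisor }D.
\end{equation}

(d) The non-nef locus $\{x:\nu(\alpha,x)>0\}$ is a countable union of analytic subsets. It contains every irreducible curve on which $\alpha$ has negative degree.

\begin{mylem}
Let $\alpha$ be a psef class on $X$ and $E$ a prime divisor on a model $\pi:Y\to X$.

$(1)$ The number $\nu_E(\alpha):=\nu(\pi^*\alpha,E)$ does not change when $E$ is replaced by its strict transform on a higher model.

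$(2)$ We have $\nu_E(\alpha)=0$ if and only if $\nu(\alpha,\pi(E))=0$.
\end{mylem}
\begin{proof}
Put $V=\pi(E)$. Fix a big class $\beta$ on $X$, and let $T_j$ be a positive current with minimal singularities in $\alpha+\beta/j$. The class $\pi^*(\alpha+\beta/j)$ is big, and every positive current in it is a pull-back. Hence $\pi^*T_j$ has minimal singularities. By (a) and (b),
$$\nu(\alpha,V)=\lim_j\nu(T_j,V),\qquad \nu_E(\alpha)=\lim_j\nu(\pi^*T_j,E).$$
A modification of $Y$ is an isomorphism over the general point of $E$, so (1) follows.

By Siu's analyticity theorem, a very general point $y\in E$ satisfies $\nu(\pi^*T_j,y)=\nu(\pi^*T_j,E)$ and $\nu(T_j,\pi(y))=\nu(T_j,V)$ for all $j$. Fix such a point. Since $\pi$ has generic rank $n$, Favre's theorem \cite{Fav99} gives a constant $C$ such that
$$\nu(T,\pi(y))\le\nu(\pi^*T,y)\le C\,\nu(T,\pi(y))$$
for every closed positive $(1,1)$-current $T$. Applying this to the $T_j$ gives (2).
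\end{proof}
Every irreducible analytic subset $V\subsetneq X$ is of the form $\pi(E)$. Indeed, by Hironaka's theorem there is a model on which the ideal of $V$ becomes invertible, and some component of the divisor $\pi^{-1}(V)$ maps onto $V$.

We next recall the properties of the volume on a compact K\"ahler manifold \cite{Bou02}. It is continuous on $H^{1,1}(X,\R)$, positive exactly on the big cone, and invariant under modifications. It does not decrease when a psef class is added, and it equals $(A^n)$ on a nef class $A$. For $\alpha$ big and $\varepsilon>0$, Fujita's approximation theorem gives a model with
\begin{equation}\label{fuj}
\pi^*\alpha=A+G,\qquad (A^n)\ge\vol(\alpha)-\varepsilon,
\end{equation}
where $A$ is a K\"ahler class and $G$ is an effective $\R$-divisor.

\begin{mythm}{\rm (Theorem 1.1 in \cite{Tos26})}.
For nef classes $\beta,\beta'$ on a compact K\"ahler manifold of dimension $n$,
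$$\vol(\beta-\beta')\ge(\beta^n)-n(\beta^{n-1}\cdot\beta').$$
\end{mythm}
On projective manifolds, this is due to Siu for algebraic classes and to Witt Nystr\"om \cite{WN19} in general. We use it only through the next lemma. Both parts are due to \cite{BDPP}, given Theorem 1, and we include the arguments to fix the exact form of the statements. Recall that an intersection number of nef classes does not decrease when one factor is replaced by a nef class that is larger in the psef order.

\begin{mylem}
Let $X$ be K\"ahler.

$(1)$ If $\alpha$ is big, then in \eqref{fuj} we have $(A^{n-1}\cdot G)\le K\sqrt\varepsilon$ for $\varepsilon\le1$, where $K$ depends only on $X$ and $\alpha$.

$(2)$ If $\alpha$ is not psef, there is a polarised model with $(\pi^*\alpha\cdot\omega^{n-1})<0$. If $X$ is projective and $\alpha\in\NS_\R(X)$, one can take $\omega$ very ample.
\end{mylem}
\begin{proof}
(1) Choose a K\"ahler class $\eta$ with $\eta\pm\alpha$ K\"ahler. Put $U=\pi^*(\eta+\alpha)$ and $U'=A+\pi^*\eta$, so that $G=U-U'$. The classes $A,U,U'$ are nef and at most $2\pi^*\eta$ in the psef order, so their intersection numbers are at most $2^n(\eta^n)$. For $0<t\le1$, Theorem 1 gives
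$$\vol(\alpha)\ge\vol\big((A+tU)-tU'\big)\ge(A^n)+nt(A^{n-1}\cdot G)-K't^2,$$
where $K'$ depends only on $n$ and $(\eta^n)$. Take $t=\sqrt\varepsilon$.

(2) Let $\eta$ be a K\"ahler class, and let $t_0>0$ be the least $t$ such that $\alpha+t\eta$ is psef. For $t>t_0$, the number $v=\vol(\alpha+t\eta)$ is positive, and it tends to $0$ as $t\to t_0$. By (1), we can write $\pi^*(\alpha+t\eta)=A+G$ with $v/2\le(A^n)\le v$ and $(A^{n-1}\cdot G)\le v$. The Khovanskii--Teissier inequality yields
$$(\pi^*\alpha\cdot A^{n-1})\le2v-t_0(\eta^n)^{1/n}(v/2)^{(n-1)/n},$$
which is negative for small $v$. In the algebraic case, take $\eta$ ample. Then $A$ is an ample class in $\NS_\R(Y)$, and we replace it by a multiple of a nearby rational class.
\end{proof}

\section{Zariski decomposition on a polarised model}
In this section, we fix a polarised model $(Y,\omega)$ and write $q=q_\omega$. Two distinct prime divisors intersect in an effective cycle, possibly zero. Hence
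\begin{equation}\label{off}
q(D,D')\ge0\quad\text{for effective $D,D'$ with no common component.}
\end{equation}
By the Hodge index theorem, $q$ has signature $(1,h^{1,1}(Y)-1)$.

\begin{mylem}
Let $F_1,\dots,F_r$ be prime divisors with $(q(F_i,F_j))$ negative definite. If $M=\sum m_iF_i$ satisfies $q(M,F_i)\le0$ for all $i$, then $M$ is effective. In particular, the divisor $R$ of Definition A is effective.
\end{mylem}
\begin{proof}
Write $M=M_+-M_-$ with $M_\pm$ effective and without common component. Then $0\ge q(M,M_-)\ge-q(M_-,M_-)$, so $M_-=0$. For the last assertion, note that $q(R-E,F_i)=-q(E,F_i)\le0$.
\end{proof}

The following construction is Bauer's proof \cite{Bau09} of the Zariski decomposition on surfaces, applied to $q$.

\begin{myprop}
Let $\beta$ be a psef class on $Y$. Let $\cD_\omega(\beta)$ be the set of effective $\R$-divisors $M$ such that $q(\beta-M,D)\ge0$ for every prime divisor $D$.

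$(1)$ $\cD_\omega(\beta)$ has a least element $N_\omega(\beta)$, and $N_\omega(\beta)\le N(\beta)$.

$(2)$ We have $q(\beta-N_\omega(\beta),D)=0$ for every component $D$ of $N_\omega(\beta)$.

$(3)$ The matrix of $q$ on the components of $N_\omega(\beta)$ is negative definite.

$(4)$ If $\eta$ is nef, then $N_\omega(\beta+\eta)\le N_\omega(\beta)$.

$(5)$ Each coefficient of $N_\omega(\beta)$ is lower semi-continuous in $\omega$, and is unchanged when $\omega$ is rescaled.
\end{myprop}
\begin{proof}
(1) By \eqref{Z}, we have $N(\beta)\in\cD_\omega(\beta)$. Let $M',M''\in\cD_\omega(\beta)$, and let $M$ be their coefficient-wise minimum. Given a prime divisor $D$, we may assume that $\ord_DM=\ord_DM'$. Then by \eqref{off},
$$q(\beta-M,D)=q(\beta-M',D)+q(M'-M,D)\ge0.$$
So $\cD_\omega(\beta)$ is stable under minima. Its elements that are at most $N(\beta)$ form a non-empty compact set. An element of this set whose sum of coefficients is minimal is therefore the least element of $\cD_\omega(\beta)$. Call it $N$.

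(2) Suppose that $q(\beta-N,D)>0$ for a component $D$ of $N$. By \eqref{off}, we get $N-\varepsilon D\in\cD_\omega(\beta)$ for small $\varepsilon>0$, which contradicts minimality.

(3) The matrix is symmetric with non-negative off-diagonal entries. By the Perron--Frobenius theorem, its largest eigenvalue $\lambda$ has an eigenvector with non-negative entries. This is an effective divisor $M\ne0$ supported on $N$. If $\lambda\ge0$, then $q(M,D)\ge0$ for the components $D$ of $N$, and hence for all prime divisors by \eqref{off}. Then $N-\varepsilon M\in\cD_\omega(\beta)$ for small $\varepsilon>0$, again a contradiction.

(4) This follows from $\cD_\omega(\beta)\subset\cD_\omega(\beta+\eta)$.

(5) If $\omega_j\to\omega$, the divisors $N_{\omega_j}(\beta)$ lie between $0$ and $N(\beta)$. Each of their limit points belongs to $\cD_\omega(\beta)$, and so is at least $N_\omega(\beta)$. Rescaling $\omega$ does not change $\cD_\omega(\beta)$.
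\end{proof}

\begin{myrem}
Assume that $Y$ is projective, $\beta\in\NS_\R(Y)$, and $\omega$ is the class of a very ample divisor. Let $S$ be the intersection of $n-2$ very general members of its linear system. The surface $S$ meets the non-nef locus of $Z(\beta)$ in a countable set, so $Z(\beta)|_S$ is nef by (d). By Bertini's theorem, the components $D$ of $N(\beta)$ cut distinct reduced irreducible curves on $S$. The class
$$(\beta-N_\omega(\beta))|_S=Z(\beta)|_S+(N(\beta)-N_\omega(\beta))|_S$$
is non-negative on these curves by definition, and on all other curves by the displayed formula. By (2) and (3), $N_\omega(\beta)|_S$ is therefore the negative part of the classical Zariski decomposition of $\beta|_S$.
\end{myrem}

\section{Computation of minimal multiplicities}
On a fixed model, $N_\omega(\beta)$ can vanish for all $\omega$ although $N(\beta)\ne0$; see Section 6. To recover $N(\beta)$, we have to choose both the model and the polarisation. We take the K\"ahler part of a Fujita approximation, and add to it a small multiple of a fixed class.

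\begin{myprop}
Let $X$ be K\"ahler and let $\alpha=H+B$, with $H$ a K\"ahler class and $B$ an effective $\R$-divisor. There is a constant $c\ge1$ with the following property. Let $\pi^*\alpha=A+G$ on a model, with $A$ K\"ahler, $G$ effective and $(A^n)\ge\vol(\alpha)/2$. For $0<t\le1$, put
$$s=\frac{t}{2nc},\qquad \omega=A+s\,\pi^*H.$$
Then the divisor $N(\alpha)-\pi_*N_\omega(\pi^*\alpha)$ is effective, and
$$\big(H^{n-1}\cdot(N(\alpha)-\pi_*N_\omega(\pi^*\alpha))\big)\le t\,(H^{n-1}\cdot B)+\frac{2c\,(2nc)^{n-2}}{t^{n-1}}\,(A^{n-1}\cdot G).$$
\end{myprop}
\begin{proof}
The divisor is effective by Proposition 1(1), since $\pi_*N(\pi^*\alpha)=N(\alpha)$ by Lemma 1(1). Fix a K\"ahler class $\eta$ with $\eta-\alpha$ K\"ahler, and set
$$c=1+\frac{2^{n-1}(\eta^n)}{\vol(\alpha)}.$$
We keep the letters $H,B,\eta$ for the pull-backs to $Y$. Write $q=q_\omega$, $N=N_\omega(\pi^*\alpha)$ and $P=\pi^*\alpha-N$. Consider the $\R$-divisor
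$$\Delta=G-(1-t)N-tB=\Delta_+-\Delta_-,$$
where $\Delta_\pm$ are effective and have no common component. We have $0\le\Delta_+\le G$, and in cohomology
$$(1-t)P+tH=A+\Delta .$$
Our goal is to show that $\Delta_+$ is small.

Pair this equality with $\Delta_+$. We have $q(P,\Delta_+)\ge0$ by the definition of $N$, and $q(\Delta_-,\Delta_+)\ge0$ by \eqref{off}. Together with the Hodge index theorem, this gives
$$t\,q(H,\Delta_+)\le q(A,\Delta_+)+q(\Delta_+,\Delta_+)\le q(A,\Delta_+)\Big(1+\frac{q(A,\Delta_+)}{q(A,A)}\Big).$$
The classes $\eta-G$, $\eta-A$ and $2\eta-\omega$ are psef. Hence
$$q(A,\Delta_+)\le q(A,G)\le q(A,\eta)\le2^{n-2}(\eta^n).$$
On the other hand, $q(A,A)\ge(A^n)\ge\vol(\alpha)/2$. We conclude that
\begin{equation}\label{one}
t\,q(H,\Delta_+)\le c\,q(A,\Delta_+).
\end{equation}

We now use the choice of $\omega$. We have the identity
$$A\cdot\omega^{n-2}=A^{n-1}+sH\cdot\sum_{j=0}^{n-3}\omega^j\cdot A^{n-2-j},$$
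where the sum is empty for $n=2$. The classes $A$, $H$ and $\omega-A$ are nef, so $(H\cdot\omega^j\cdot A^{n-2-j}\cdot\Delta_+)\le q(H,\Delta_+)$ for each $j$. Therefore
\begin{equation}\label{two}
q(A,\Delta_+)\le(A^{n-1}\cdot G)+(n-2)s\,q(H,\Delta_+).
\end{equation}
Since $c(n-2)s\le t/2$, inequalities \eqref{one} and \eqref{two} imply
\begin{equation}\label{three}
s^{n-2}(H^{n-1}\cdot\Delta_+)\le q(H,\Delta_+)\le\frac{2c}{t}(A^{n-1}\cdot G).
\end{equation}

Finally, $\pi^*\alpha$ contains the sum of a K\"ahler form and the current $[G]$. By (b), we get $G\ge N(\pi^*\alpha)$, and so $\pi_*G\ge N(\alpha)$. Thus, as divisors on $X$,
$$N(\alpha)-\pi_*N\le\pi_*\big(G-(1-t)N\big)\le tB+\pi_*\Delta_+ .$$
We intersect with $H^{n-1}$ and apply \eqref{three}.
\end{proof}

\begin{proof}[Proof of Theorem B]
By Proposition 1(1) and Lemma 1(1), we always have $\ord_EN_\omega(\pi^*\alpha)\le\nu_E(\alpha)$. For the other inequality, we may replace $X$ by $Y_0$. So we assume that $X$ is K\"ahler and $E\subset X$.

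Suppose first that $\alpha$ is big. After replacing $X$ by a further model, we can write $\alpha=H+B$ as in Proposition 2. Let $\delta>0$. First choose $t$ such that $t(H^{n-1}\cdot B)\le\delta$. Then use Lemma 2(1) to choose a Fujita approximation, with $(A^n)\ge\vol(\alpha)/2$, for which the second term in Proposition 2 is also at most $\delta$. Since $N(\alpha)-\pi_*N_\omega(\pi^*\alpha)$ is effective, we get
$$\nu_E(\alpha)-\ord_EN_\omega(\pi^*\alpha)\le\frac{2\delta}{(H^{n-1}\cdot E)}.$$
The denominator is positive and independent of $\delta$. This proves the big case.

If $\alpha$ is only psef, let $\eta$ be a K\"ahler class. By Proposition 1(4) and the big case, the supremum for $\alpha$ is at least $\nu_E(\alpha+\varepsilon\eta)$ for every $\varepsilon>0$. We conclude by (a).

In the algebraic case, all models are projective, and we take $\eta$ ample. The classes $H$ and $A$ differ from algebraic classes by divisors, so the class $\omega$ constructed above lies in $\NS_\R(Y)$. By Proposition 1(5), it can be replaced, with arbitrarily small loss, by a very ample multiple of a nearby rational class.
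\end{proof}

Theorem B expresses the convex function $\nu_E$ as a supremum of explicit linear forms.

\begin{mycor}
In the situation of Theorem B,
$$\nu_E(\alpha)=\sup\big\{-(\pi^*\alpha\cdot M\cdot\omega^{n-2})\big\}.$$
The supremum is over the polarised models dominating $Y_0$ and the effective $\R$-divisors $M$ on them such that $q_\omega(M,E)\ge-1$ and $q_\omega(M,D)\ge0$ for every prime divisor $D\ne E$.
\end{mycor}
\begin{proof}
For such an $M$, inequality \eqref{Z} gives
$$-q_\omega(\pi^*\alpha,M)\le-q_\omega(N(\pi^*\alpha),M)\le\nu_E(\alpha).$$
If $\nu_E(\alpha)=0$, equality holds for $M=0$. Otherwise, consider a polarised model on which $E$ is a component of $N=N_\omega(\pi^*\alpha)$. By Proposition 1(3), there is a divisor $M$ supported on $N$ with $q_\omega(M,E)=-1$ and $q_\omega(M,D)=0$ for the other components $D$ of $N$. It is effective by Lemma 3, and it satisfies the remaining inequalities by \eqref{off}. By Proposition 1(2),
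$$-q_\omega(\pi^*\alpha,M)=-q_\omega(N,M)=\ord_EN.$$
We conclude by Theorem B.
\end{proof}

\section{Duality theorem}
We prove a more general form of Theorem A, in which the minimal multiplicities are required to vanish along an arbitrary family of subvarieties.

\begin{mythm}
Let $\Sigma$ be a set of proper irreducible analytic subsets of $X$. For $\alpha\in H^{1,1}_{BC}(X,\R)$, the following are equivalent.

$(1)$ The class $\alpha$ is psef, and $\nu(\alpha,V)=0$ for all $V\in\Sigma$.

$(2)$ On every polarised model, we have $(\pi^*\alpha\cdot\omega^{n-1})\ge0$, and
$$\big(\pi^*\alpha\cdot R(E;F_1,\dots,F_r)\cdot\omega^{n-2}\big)\ge0$$
whenever $\pi(E)\in\Sigma$, $\pi(F_i)\notin\Sigma$ for all $i$, and $(q_\omega(F_i,F_j))$ is negative definite.

If $X$ is projective and $\alpha\in\NS_\R(X)$, it is enough to take $\omega$ very ample in $(2)$.
\end{mythm}
\begin{proof}
Assume (1). The first inequality in (2) is clear. Put $\beta=\pi^*\alpha$ and $R=R(E;F_1,\dots,F_r)$. Since $R$ is effective, \eqref{Z} gives $q_\omega(Z(\beta),R)\ge0$. By Lemma 1(2), $E$ is not a component of $N(\beta)$. So a component $D$ of $N(\beta)$ is either one of the $F_i$, in which case $q_\omega(D,R)=0$, or is not a component of $R$, in which case $q_\omega(D,R)\ge0$. Hence $q_\omega(\beta,R)\ge0$.

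Assume (2). By Lemma 2(2), the pull-back of $\alpha$ to a model is psef, and so $\alpha$ is psef. Suppose that $\nu(\alpha,V)>0$ for some $V\in\Sigma$. By Lemma 1(2) and Theorem B, there is a polarised model on which $N=N_\omega(\pi^*\alpha)$ has a component with image $V$. In the algebraic case, we can take $\omega$ very ample. Write
$$N=\sum_{j=1}^pa_jE_j+\sum_{i=1}^rb_iF_i,\qquad \pi(E_j)\in\Sigma,\quad\pi(F_i)\notin\Sigma,$$
with positive coefficients and $p\ge1$. By Proposition 1(3), the divisors $R_j=R(E_j;F_1,\dots,F_r)$ are defined.

The divisor $M=\sum a_jR_j$ is non-zero, supported on $N$, and orthogonal to the $F_i$. The difference $N-M$ is a linear combination of the $F_i$. By Proposition 1(2) and (3),
$$\sum_ja_j\,q_\omega(\pi^*\alpha,R_j)=q_\omega(\pi^*\alpha,M)=q_\omega(N,M)=q_\omega(M,M)<0.$$
So one of the $R_j$ violates (2), a contradiction.
\end{proof}

Theorem A is the case where $\Sigma$ consists of all proper irreducible analytic subsets of codimension at most $k$. The case where $\Sigma$ consists of a single point gives a numerical description of the non-nef locus of a psef class.

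We next give a criterion by restriction, in the spirit of P\u{a}un's criterion for nefness.

\begin{mycor}
A psef class $\alpha$ is nef in codimension $k$ if and only if, on every model, there is an effective $\R$-divisor $M$ such that every component of $M$ has image of codimension greater than $k$, and $(\pi^*\alpha-M)|_D$ is psef for every prime divisor $D$.
\end{mycor}
\begin{proof}
If $\alpha\in\cN_k$, take $M=N(\pi^*\alpha)$ and use (c) and Lemma 1(2). Conversely, such an $M$ lies in $\cD_\omega(\pi^*\alpha)$ for every $\omega$, so that $N_\omega(\pi^*\alpha)\le M$. By Theorem B, $\nu_E(\alpha)=0$ whenever the image of $E$ has codimension at most $k$. We conclude by Lemma 1(2).
\end{proof}

We also obtain the analogue of Kleiman's ampleness criterion. Recall from \cite{Bou04} that the non-K\"ahler locus $E_{nK}(\alpha)$ of a big class is the set of points at which every K\"ahler current in $\alpha$ has positive Lelong number. It is analytic, and it is the exact singular locus of some K\"ahler current in $\alpha$ with analytic singularities.

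\begin{mycor}
Let $X$ be K\"ahler. A class $\alpha$ is big, with all components of $E_{nK}(\alpha)$ of codimension greater than $k$, if and only if $(\alpha\cdot\gamma)>0$ for all $\gamma\in\cM_k\smallsetminus\{0\}$.
\end{mycor}
\begin{proof}
By Theorem A, the second condition says that $\alpha$ is in the interior of $\cN_k$. Under the first condition, take a K\"ahler current in $\alpha$ that is singular exactly along $E_{nK}(\alpha)$. Adding small smooth closed forms to it and using (b), we see that all classes near $\alpha$ lie in $\cN_k$.

Conversely, let $\alpha$ be an interior point. Then $\alpha-\varepsilon\eta$ is big and lies in $\cN_k$, for a K\"ahler class $\eta$ and small $\varepsilon>0$. Add a K\"ahler form in $\varepsilon\eta$ to a current with minimal singularities in $\alpha-\varepsilon\eta$. By (b), the resulting K\"ahler current has generic Lelong number zero along every $V$ of codimension at most $k$. So no such $V$ is contained in $E_{nK}(\alpha)$.
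\end{proof}

\section{Examples and counter-examples}
We start from a case of Cutkosky's construction, as used in \cite[Section 5]{Wu}. For $n\ge3$, let
$$W=\P\big(\cO\oplus\cO(2)^{\oplus(n-1)}\big)\to\P^1$$
be the projective bundle of one-dimensional quotients. Let $h$ be the tautological class and $f$ the class of a fibre. The summands $\cO(2)$ give divisors $D_1,\dots,D_{n-1}\in|h-2f|$, whose intersection is the section $C=\P(\cO)$. Put $L_W=h-f$. Then $(L_W\cdot C)=-1$. Since $L_W\sim D_i+f$ for each $i$, the base locus of $|L_W|$ is $C$. Moreover $h+f$ is ample and $3L_W=2(h-2f)+(h+f)$, so $L_W$ is big.

We modify this example in two steps. We first pass to a finite cover that is also finite over an abelian variety, in order to exclude small modifications. We then blow up a point on a negative curve. The second step follows Viehweg's example in \cite[Section 6]{BDPP} of a non-nef locus that is larger than the union of the negative curves.

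\begin{proof}[Proof of Theorem C]
Let $\mathcal A$ be an abelian variety of dimension $n$, and choose finite morphisms $W\to\P^n$ and $\mathcal A\to\P^n$. After composing one of them with a general automorphism of $\P^n$, the fibre product is smooth of pure dimension $n$, by Kleiman's transversality theorem \cite{Kle74}. Let $X_0$ be one of its connected components. It is finite and surjective over both $W$ and $\mathcal A$.

Let $L_0$ be the pull-back of $L_W$ to $X_0$. It is big, and its base locus is contained in the one-dimensional preimage $\Gamma$ of $C$. Choose a point $x$ on a component of $\Gamma$ that maps onto $C$. By (d), we have $\nu(c_1(L_0),x)>0$. Let $\mu:X\to X_0$ be the blow-up of $x$, with exceptional divisor $E$, and put $L=\mu^*L_0$.

(1) By Lemma 1(2), we have $\nu(c_1(L),E)>0$.

(2) Let $V\subset X$ be an irreducible subvariety of positive dimension that is not the strict transform of a component of $\Gamma$. If $V\subset E$, then $L|_V$ is trivial. Otherwise $\mu(V)\not\subset\Gamma$, and $L|_V$ has a non-zero section. This proves both assertions.

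(3) Let $X\dashrightarrow X'$ be as in the statement. We first show that the induced map $X'\dashrightarrow\mathcal A$ is a morphism. Take a projective resolution $g:Y\to X'$ on which it becomes a morphism $a:Y\to\mathcal A$. Suppose that a curve $C'$ is contracted by $g$ but not by $a$, and let $\widetilde C'$ be its normalisation. The map $\Pic^0(\mathcal A)\to\Pic^0(\widetilde C')$ is non-zero. Hence there is a numerically trivial divisor $M$ on $Y$ such that $\cO_Y(M)$ is not torsion on $\widetilde C'$.

Since $X'$ is $\Q$-factorial, the $\Q$-divisor $M-g^*g_*M$ is defined. It is $g$-exceptional and numerically trivial over $X'$, so it vanishes by the negativity lemma \cite[Lemma 3.39]{KM98}. A multiple of $\cO_Y(M)$ is then trivial on $C'$, a contradiction. Thus $a$ contracts the connected fibres of $g$, and it factors through the normal variety $X'$.

The graph of $X'\dashrightarrow X_0$ now lies in $X'\times_{\mathcal A}X_0$, so it is finite and birational over $X'$. We therefore have a birational morphism $\mu':X'\to X_0$. Its only exceptional prime divisor is the strict transform $E'$ of $E$. As $X_0$ is smooth, an ample divisor on $X'$ can be written as $\mu'^*D-bE'$. We have $b\ge0$ by the negativity lemma, and $b\ne0$ since $\mu'$ is not finite. So $-E'$ is $\mu'$-ample. The valuation defined by $E'$ is the order of vanishing at $x$, whence $\mu'_*\cO_{X'}(-mE')=\mathfrak m_x^m$. We conclude that
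$$X'=\operatorname{Proj}_{X_0}\bigoplus_{m\ge0}\mathfrak m_x^m=X.\qedhere$$
\end{proof}

\begin{myrem}
Let $T\in c_1(L)$ be the pull-back of the positive current defined by a basis of $H^0(X_0,L_0)$. Its Lelong numbers vanish outside $\mu^{-1}(\Gamma)$. For $1\le k\le n-2$, the only component of codimension at most $k$ of its Lelong upper-level sets is $E$, and $L|_E$ is trivial. The criterion conjectured in \cite[Remark 6]{Wu} would then make $L$ nef in codimension $k$, contrary to (1).

By (2), we also have $N_\omega(c_1(L))=0$ for every K\"ahler class $\omega$ on $X$. So the passage to higher models is necessary in Theorem B and in Corollary 2.
\end{myrem}

\begin{myrem}
We end with an explicit computation for $n=3$. Let $X$ be the blow-up of $W$ at a point of $C$, and let $\alpha$ be the pull-back of $c_1(L_W)$. Let $Y\to X$ be the blow-up of the strict transform of $C$, whose normal bundle is $\cO(-3)^{\oplus2}$. Its exceptional divisor is $F\cong\P^1\times\P^1$, with fibre $\ell$ and horizontal ruling $\sigma$. Let $E\subset Y$ be the strict transform of the first exceptional divisor. It meets $F$ along a fibre.

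For a K\"ahler class $\omega$ on $Y$, write $\omega|_F=a\sigma+b\ell$ with $a,b>0$, and let $d>a$ be the degree of $\omega$ on a general line of $E$. Then
$$q_\omega(E,E)=-d,\qquad q_\omega(E,F)=a,\qquad q_\omega(F,F)=-3a-b,$$
$$q_\omega(\pi^*\alpha,E)=0,\qquad q_\omega(\pi^*\alpha,F)=-a.$$
Hence $R(E;F)=E+\frac{a}{3a+b}F$. The corresponding generator of $\cM_1$ has $\alpha$-degree $-a^2/(3a+b)<0$. It detects that $\alpha\notin\cN_1$, although $\alpha$ is non-negative on every curve that moves in a divisor of $X$.

Solving the two orthogonality equations gives
$$\ord_EN_\omega(\pi^*\alpha)=\frac{a^2}{(3a+b)d-a^2}<\frac12 .$$
The linear system $|h-2f-E-F|$ is free, so the class
$$\pi^*\alpha-\tfrac12(E+F)=\tfrac12h+\tfrac12(h-2f-E-F)$$
is nef, and $\nu_E(\alpha)\le\frac12$. This class has $(a,b,d)=(\frac12,0,\frac12)$. When $\omega$ tends to it, the coefficient above tends to $\frac12$. Thus $\nu_E(\alpha)=\frac12$, and it is obtained as a limit in the way described by Proposition 2.
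\end{myrem}

\end{document}
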